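\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[A short proof of the height gap theorem]
{A short proof of the height gap theorem for finite subsets of $GL_{d}(\Qbar)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Breuillard's height gap theorem says that a finite subset $F$ of
$GL_d(\Qbar)$ generating a non virtually solvable group has normalized height
$\hh(F)>\varepsilon(d)>0$. We prove it by comparing two bounds for the rank of
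the matrix $\big(\tr((xy)^p)\big)_{x,y}$, where $p$ is a fixed prime and $x,y$
run over short words in $F$. The proof uses the product formula, the Frobenius
congruence and the representations of $SL_2$. A small refinement shows that one
may take $\varepsilon(d)=(2d)^{-9d}$.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lehmer's problem asks for a lower bound $c/D$ on the Weil height of a non-zero
algebraic number of degree $D$ other than a root of unity. The numbers
$2^{1/D}$ show that the degree has to appear in such a bound. Breuillard
\cite{Br} discovered that it disappears when the number is replaced by a finite
set of matrices generating a non virtually solvable group. In this paper we
give a short proof of his theorem, based on a congruence which goes back to
Dobrowolski's work \cite{Dob} on Lehmer's problem. We begin with the height in
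question.

\bigskip

\textit{Definitions.}

For a number field $K$, write $V_K$ for its set of places. For $v\in V_K$, let
$n_v$ be the local degree and let $|\cdot|_v$ extend the usual real or $p$-adic
absolute value of $\Q$. Give $K_v^d$ the Euclidean norm if $v$ is infinite and
the sup norm if $v$ is finite, and let $\|\cdot\|_v$ be the operator norm. The
\textbf{heights} of a number $\lambda\in K$ and of a finite set
$F\subset GL_d(K)$ are
\[
h(\lambda)=\sum_{v\in V_K}\frac{n_v}{[K:\Q]}\log^+|\lambda|_v,\qquad
h(F)=\sum_{v\in V_K}\frac{n_v}{[K:\Q]}\log^+\max_{f\in F}\|f\|_v .
\]
They are unchanged when $K$ is enlarged. Let $F^n$ be the set of products of $n$
elements of $F$. The sequence $h(F^n)$ is subadditive, and the
\textbf{normalized height} of $F$ is
\[
\hh(F)=\lim_{n\to\infty}\frac1n h(F^n).
\]

\bigskip

\textit{The height gap.}

\begin{theorem}[Height gap, {\cite[Theorem 3.1]{Br}}]\label{main}
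For every $d$ there is $\varepsilon(d)>0$ such that $\hh(F)>\varepsilon(d)$ for
all finite sets $F\subset GL_d(\Qbar)$ which generate a non virtually solvable
group.
\end{theorem}

The set $F$ need not be symmetric, its size is arbitrary, and it need not act
irreducibly. Since virtually solvable groups are amenable, the statement
includes \cite[Theorem 1.2]{Br}, which concerns non amenable groups.

\bigskip

\textit{Motivation and earlier work.}

Theorem \ref{main} is the arithmetic input in the uniform Tits alternative
\cite{BrT} and in the uniform spectral gaps of Becker and Breuillard \cite{BB}.
The original proof first reduces to two generic elements of a simple algebraic
group. It combines a spectral radius formula for sets of matrices, the geometry
of symmetric spaces and buildings, and estimates in Chevalley groups. It then
concludes with Bilu's equidistribution theorem \cite{Bilu} and Zhang's theorem
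on small points of tori \cite{Zhang}.

The closest earlier work, and the simplest earlier proof that we know, is due
to Chen, Hurtado and Lee \cite{CHL}, who treat symmetric sets $F$. They apply
the product formula to $\tr(w(A,B))-d$, where $w$ is one of Thom's almost laws
for the unitary group \cite{Thom}. To make this number non-zero they use Borel's
theorem on the dominance of word maps \cite{Borel} and the escape lemma of
Eskin, Mozes and Oh \cite{EMO}. To pass from norms to $\hh$ they use two results
of \cite{Br}: the spectral radius formula, and the growth of displacement in
non-positive curvature.

We also apply the product formula to a single number, but ours is small at the
places above a prime $p$ and is a polynomial in eigenvalues. So we need no
almost laws, no theorem on word maps, and no information about matrix norms
except that they bound eigenvalues. The only escape we need is a count of
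dimensions.

Two of our three steps adapt known arguments. The use of the Frobenius
congruence in Section \ref{global} is Dobrowolski's, in the form in which
Schmidt \cite{Sch} and Bombieri and Zannier \cite{BZ} applied it to subvarieties
of tori (see \cite[\S4.2]{BG}). The dimension count in Section \ref{reduc} is a
linear form of the escape lemma; such forms appear in \cite{BDH} and
\cite[Lemma 3.1]{BB}. What appears to be new is the idea of applying them to the
matrix $\big(\tr((xy)^p)\big)$, whose rank detects non-solvability.

\bigskip

\textit{Outline of the proof of Theorem \ref{main}.}

Let $x$ and $y$ run over the words in $F$ of bounded length. The matrix
$\big(\tr(xy)\big)$ has rank at most $d^2$, because its entries are linear in
$x$. Modulo a prime $p$ we have $\tr((xy)^p)\equiv\tr(xy)^p$, at least when the
eigenvalues are integral. So the minors of size $d^2+1$ of
$\big(\tr((xy)^p)\big)$ are divisible by $p$. If the eigenvalues have small
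height and $p$ is large, the product formula makes these minors vanish.

On a torus this is no contradiction, since $x\mapsto x^p$ is then a
homomorphism and $\tr(x^p)$ is the character of a representation of dimension
$d$. But if the Zariski closure of $\langle F\rangle$ has a non solvable
identity component, it receives a non-trivial homomorphism from $SL_2$. The
translates of $\tr(x^p)$ then span a representation of $SL_2$ with a weight at
least $p$. This forces the rank to exceed $p$.

\bigskip

\textit{Outline of the paper.}

Section \ref{heights} bounds the height of an eigenvalue by $\hh$, and Section
\ref{state} states the results about eigenvalues that we actually prove.
Sections \ref{reduc}, \ref{rank} and \ref{global} contain the three steps, which
are put together in \S\ref{proofmain}. The explicit constants are computed in
\S\ref{proofexp}, which is not needed for Theorem \ref{main}.

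\section{Normalized height and eigenvalues}\label{heights}

We fix an embedding $\Qbar\subset\C$. We assume $d\geq2$, as Theorem \ref{main}
is empty for $d=1$. The product formula says that
$\sum_{v}n_v\log|a|_v=0$ for $a\in K^\times$. We also use, for a prime $p$,
\begin{equation}\label{degrees}
\sum_{v\text{ infinite}}\frac{n_v}{[K:\Q]}=1,\qquad
\sum_{v\text{ finite}}\frac{n_v}{[K:\Q]}\log|p|_v=-\log p .
\end{equation}
The only property of $\hh$ that we need is the following easy one (compare
\cite[\S2.2]{Br}).

\begin{lemma}\label{eigen}
Let $F\subset GL_d(\Qbar)$ be finite and $n\geq1$. If $\lambda$ is an eigenvalue
of some $w\in(F\cup\{1\})^n$, then $h(\lambda)\leq n\,\hh(F)$.
\end{lemma}

\begin{proof}
We may assume $w\neq1$, so that $w\in F^\ell$ with $1\leq\ell\leq n$. Let $K$
contain $\lambda$ and the entries of the elements of $F$. For all $k\geq1$ and
$v\in V_K$ we have $|\lambda|_v^k\leq\|w^k\|_v$, and $w^k\in F^{\ell k}$. Hence
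$k\,h(\lambda)\leq h(F^{\ell k})$. Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Statement of the results}\label{state}

By Lemma \ref{eigen}, the height gap follows from the next statement. In
\cite[Corollary 1.7]{Br} this statement is deduced from the height gap; here it
is proved directly.

\begin{theorem}[An eigenvalue of large height]\label{eig}
There are $n=n(d)\in\mathbb N$ and $\delta=\delta(d)>0$ with the following
property. If $S$ is a finite subset of $GL_d(\Qbar)$ which contains $1$ and
generates a non virtually solvable group, then some element of $S^n$ has an
eigenvalue $\lambda$ with $h(\lambda)>\delta$.
\end{theorem}

\begin{theorem}[Explicit constants]\label{explicit}
In Theorem \ref{eig} one may take $n=8(2d)^{8d-8}$ and $\delta=1/(100d^9)$. In
Theorem \ref{main} one may take $\varepsilon(d)=(2d)^{-9d}$.
\end{theorem}

\begin{remark}
A question of Breuillard, recorded in \cite{CHL}, asks whether
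$1/\varepsilon(d)$ can be polynomial in $d$. We do not settle it: our $1/\delta$
is polynomial, but our $n$ is not. We also do not reprove the other results of
\cite{Br}, such as the comparison of $\hh(F)$ with the heights of the conjugates
of $F$.
\end{remark}

\section{Preliminary reduction to the Zariski closure}\label{reduc}

Fix a prime $p$. For subsets $X,Y$ of $GL_d(\C)$, put
\[
r_p(X,Y)=\operatorname{rank}\big(\tr((xy)^p)\big)_{x\in X,\,y\in Y}.
\]
This is the dimension of the span of the columns, viewed as functions on $X$. It
is also the largest size of a non-zero minor. Since $xy$ and $yx$ are conjugate,
$r_p(X,Y)=r_p(Y,X)$.

Let $U$ be the space of functions on $GL_d(\C)$ spanned by the functions
$x\mapsto\tr((xy)^p)$, for $y\in GL_d(\C)$. These are polynomials of degree $p$
in the entries of $x$, so
\[
N=N(d,p):=\dim U
\]
is finite. The group $GL_d(\C)$ acts linearly on $U$ by right translations,
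$(g\cdot u)(x)=u(xg)$.

\begin{proposition}[Short words suffice]\label{escape}
Let $S\subset GL_d(\C)$ contain $1$, and let $\G$ be the Zariski closure in
$GL_d(\C)$ of the group $\Gamma$ generated by $S$. Then
$r_p(S^N,S^N)=r_p(\G,\G)$.
\end{proposition}

\begin{proof}
We first show that if $u\in U$ vanishes on $S^N$, then it vanishes on $\G$. Let
$Z_k\subset U$ be the subspace of functions vanishing on $S^k$, where
$S^0=\{1\}$. These subspaces decrease with $k$, so $Z_k=Z_{k+1}$ for some
$k\leq N$. For $s\in S$ we get $s\cdot Z_k=s\cdot Z_{k+1}\subset Z_k$, and then
$s\cdot Z_k=Z_k$ by dimension. Thus $\Gamma$ preserves $Z_k$. If
$u\in Z_N\subset Z_k$ and $\gamma\in\Gamma$, it follows that
$u(\gamma)=(\gamma\cdot u)(1)=0$. So $u$ vanishes on $\Gamma$, and therefore on
$\G$.

Every linear combination of columns is given by a function in $U$. Hence
$r_p(S^N,Y)=r_p(\G,Y)$ for any $Y$. Using this twice,
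\[
r_p(S^N,S^N)=r_p(\G,S^N)=r_p(S^N,\G)=r_p(\G,\G).\qedhere
\]
\end{proof}

\section{A rank estimate on algebraic groups}\label{rank}

We use two textbook facts (see \cite[Lectures 8, 11, 14 and Appendix E]{FH}).

\begin{enumerate}
\item[(a)] If $\G\subset GL_d(\C)$ is an algebraic group whose identity
component $\G^0$ is not solvable, there is a non-trivial morphism
$SL_2(\C)\to\G$. Indeed, by Levi's theorem the Lie algebra of $\G$ has a
non-zero semisimple subalgebra. This contains a copy of $\mathfrak{sl}_2$, and
the inclusion integrates to $SL_2(\C)$.
\item[(b)] A finite dimensional rational representation of $SL_2(\C)$ is a
direct sum of weight spaces, on which $\operatorname{diag}(t,t^{-1})$ acts by
$t^j$ with $j\in\Z$. A non-trivial representation has a positive weight. If
$j>0$ is a weight, then so are $j-2,j-4,\dots,-j$, and the dimension is at least
$j+1$.
\end{enumerate}

\begin{proposition}[Large rank]\label{large}
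If $\G\subset GL_d(\C)$ is an algebraic group and $\G^0$ is not solvable, then
$r_p(\G,\G)\geq p+1$.
\end{proposition}

\begin{proof}
Let $\varphi:SL_2(\C)\to\G$ be given by (a), and put
$a_t=\varphi(\operatorname{diag}(t,t^{-1}))$. The eigenvalues of $a_t$ on $\C^d$
are $t^{k_1},\dots,t^{k_d}$ for some integers $k_i$, and by (b) we may assume
$k_1\geq1$.

Let $f$ be the function $x\mapsto\tr(x^p)$ on $\G$, and let $W$ be the span of
its right translates by $\G$. By definition $\dim W=r_p(\G,\G)$. Through
$\varphi$, the space $W$ is a rational representation of $SL_2(\C)$. Write
$f=\sum_j f_j$ with $f_j\in W$ of weight $j$. Evaluating $a_t\cdot f$ at the
identity gives
\[
\sum_{i=1}^d t^{pk_i}=f(a_t)=\sum_j f_j(1)\,t^j\qquad(t\in\C^\times).
\]
Thus $f_{pk_1}\neq0$. So $pk_1$ is a weight of $W$, and $\dim W\geq pk_1+1$ by
(b).
\end{proof}

\section{Local and global bounds on a determinant}\label{global}

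Let $p$ be a prime and let $x_1,\dots,x_m,y_1,\dots,y_m\in GL_d(\Qbar)$. Denote
by $\lambda_{ij1},\dots,\lambda_{ijd}$ the eigenvalues of $x_iy_j$, with
multiplicity, and let $K$ be a number field containing all of them. Set
\[
D=\det\big(\tr((x_iy_j)^p)\big)_{1\leq i,j\leq m},\qquad
H=\max_{i,j,k}h(\lambda_{ijk}),
\]
and let $M_v=\max\{1,\max_{i,j,k}|\lambda_{ijk}|_v\}$ for $v\in V_K$. Since
$\log M_v\leq\sum_{i,j,k}\log^+|\lambda_{ijk}|_v$, we have
\begin{equation}\label{MH}
\sum_{v\in V_K}\frac{n_v}{[K:\Q]}\log M_v\leq dm^2H.
\end{equation}

\begin{proposition}[Large rank forces large height]\label{frob}
Suppose that $m=d^2+1$ and $p>2\,m!\,d^m$. If $D\neq0$, then
$H>\dfrac{\log2}{p\,d\,m^3}$.
\end{proposition}

\begin{proof}
Consider the following polynomial of degree $m$ in variables $T=(T_{ijk})$:
\[
\Phi(T)=\det\big(T_{ij1}+\dots+T_{ijd}\big)_{1\leq i,j\leq m}\in\Z[T].
\]
Write $\lambda=(\lambda_{ijk})$, and let $T^p$ and $\lambda^p$ denote
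coordinatewise powers. Then $\Phi(\lambda^p)=D$. Also
$\Phi(\lambda)=\det(\tr(x_iy_j))=0$, because the $d^2+1$ matrices $x_i$ are
linearly dependent. The Frobenius congruence gives
\[
\Phi(T^p)=\Phi(T)^p+p\,\Psi(T)
\]
for some $\Psi\in\Z[T]$ of degree at most $pm$. Hence $D=p\,\Psi(\lambda)$, and
\[
|D|_v\leq|p|_v\,M_v^{pm}\qquad\text{if $v$ is finite.}
\]
At an infinite place each $\tr((x_iy_j)^p)$ has absolute value at most
$dM_v^p$. Expanding the determinant,
\[
|D|_v\leq m!\,d^m\,M_v^{pm}\qquad\text{if $v$ is infinite.}
\]
As $D\neq0$, the product formula together with \eqref{degrees} and \eqref{MH}
gives
\[
0\leq-\log p+\log(m!\,d^m)+pm\cdot dm^2H<-\log2+p\,d\,m^3H.\qedhere
\]
\end{proof}

\section{Proof of the statements of Section \ref{state}}

\subsection{Proof of Theorems \ref{eig} and \ref{main}}\label{proofmain}

Let $m=d^2+1$, let $p$ be the smallest prime greater than $2\,m!\,d^m$, and let
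$N=N(d,p)$. These numbers depend only on $d$.

Let $S$ be as in Theorem \ref{eig}, and let $\G$ be the Zariski closure of
$\Gamma=\langle S\rangle$ in $GL_d(\C)$. The group $\Gamma\cap\G^0$ has finite
index in $\Gamma$, so $\G^0$ is not solvable. By Propositions \ref{escape} and
\ref{large},
\[
r_p(S^N,S^N)=r_p(\G,\G)\geq p+1\geq m.
\]
We can therefore choose $x_1,\dots,x_m,y_1,\dots,y_m\in S^N$ with $D\neq0$. By
Proposition \ref{frob}, one of the products $x_iy_j\in S^{2N}$ has an eigenvalue
of height greater than $\delta=\log2/(p\,d\,m^3)$. This proves Theorem
\ref{eig} with $n=2N$.

If $F$ is as in Theorem \ref{main}, apply this to $S=F\cup\{1\}$. Lemma
\ref{eigen} gives $\hh(F)>\delta/n$, which proves Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{explicit}}\label{proofexp}

We repeat the argument with a larger minor, which is divisible by a higher power
of $p$ and so allows a smaller prime. (Determinants are used in a similar way in
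the proof of Dobrowolski's theorem by Cantor and Straus \cite{CS}.) Take
$m=2d^2$ and, by Bertrand's postulate, a prime $p$ with $4d^4<p\leq8d^4$. Since
$p+1\geq m$, we again find $x_i,y_j\in S^N$ with $D\neq0$, where $N=N(d,p)$. We
keep the notation of Section \ref{global}.

\medskip

\textit{The height.} Let $v$ be a finite place with valuation ring
$\mathcal O\subset K$, and choose $\mu\in K$ with $|\mu|_v=M_v$. If $v\nmid p$,
then $|D|_v\leq M_v^{pm}$ by the ultrametric inequality. Suppose that $v\mid p$.
The matrices
\[
A=\big(\mu^{-1}\tr(x_iy_j)\big),\qquad A'=\big(\mu^{-p}\tr((x_iy_j)^p)\big)
\]
have entries in $\mathcal O$, and $A$ has rank at most $d^2$. As $\mathcal O$ is
a principal ideal domain, the columns of $A$ generate a free module of rank at
most $d^2$. So $A=BC$ with $B$ and $C$ matrices over $\mathcal O$ of sizes
$m\times d^2$ and $d^2\times m$. Modulo $p\mathcal O$,
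\[
A'_{ij}=\sum_{k=1}^d(\lambda_{ijk}/\mu)^p\equiv A_{ij}^p
\equiv\sum_{l=1}^{d^2}B_{il}^p\,C_{lj}^p .
\]
Thus $A'=R+pE$, where $R$ and $E$ have entries in $\mathcal O$ and $R$ has rank
at most $d^2$. Expand $\det A'$ by multilinearity in the columns. A non-zero term
uses at most $d^2$ columns of $R$, hence at least $d^2$ columns of $pE$. So
$\det A'\in p^{d^2}\mathcal O$. Since $D=\mu^{pm}\det A'$, we have in both cases
\[
|D|_v\leq|p|_v^{d^2}M_v^{pm}.
\]
At an infinite place, Hadamard's inequality gives
\[
|D|_v\leq(\sqrt m\,d\,M_v^p)^m=(2d^4)^{d^2}M_v^{pm}.
\]
The product formula, \eqref{degrees} and \eqref{MH} now yield
\[
d^2\log2<d^2\log\frac{p}{2d^4}\leq p\,d\,m^3H\leq64\,d^{11}H .
\]
Hence $H>1/(100d^9)$.

\medskip

\textit{The length.} Let $e_k$ and $c_k$ be the elementary and the complete
symmetric polynomials in $z_1,\dots,z_d$. Taking the logarithmic derivative of
$\prod_i(1-z_it)$ gives Newton's identity
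$\sum_iz_i^p=\sum_{k=1}^d(-1)^{k-1}k\,e_kc_{p-k}$. In other words,
\[
\tr(x^p)=\sum_{k=1}^d(-1)^{k-1}k\,\tr\rho_k(x),\qquad
\rho_k=\Lambda^k\C^d\otimes\Sym^{p-k}\C^d .
\]
So $U$ lies in the span of the matrix coefficients of $\rho_1,\dots,\rho_d$. We
have $\dim\rho_k\leq\binom dk p^{d-1}$, and therefore
\[
N\leq\sum_{k=1}^d(\dim\rho_k)^2\leq4^dp^{2d-2}\leq4(2d)^{8d-8}.
\]
As $1\in S$, the products $x_iy_j$ lie in $S^n$ for $n=8(2d)^{8d-8}$. This proves
the first assertion. Finally, Lemma \ref{eigen} and $d\geq2$ give
\[
\hh(F)>\frac1{800\,d^9\,(2d)^{8d-8}}>(2d)^{-8d-2}\geq(2d)^{-9d},
\]
which is the second. \qed

\end{document}
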